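\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\spinc}{\mathrm{Spin}^c}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\rKh}{\widetilde{\mathrm{Kh}}}
\newcommand{\PFH}{\widetilde{\mathrm{PFH}}}
\newcommand{\PKC}{\widetilde{\mathrm{PKC}}}
\newcommand{\Nov}{\widetilde{\Lambda}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tb}{\overline{\mathrm{tb}}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\frakt}{\mathfrak{t}}

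\title{Plane Floer homology and the crossing number of a concordance class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a reduced alternating diagram has the fewest crossings among all diagrams of all links in its smooth concordance class, provided that it is special, has square-free determinant, or more generally passes a finite test on a Goeritz matrix. The reason is that every concordance starting at such a link, ribbon or not, is injective on Khovanov homology. Injectivity also holds for quasi-alternating links of square-free determinant, so the Jones polynomial is a concordance invariant of these links. The proof treats plane Floer homology as a Lee homology for odd Khovanov homology.
\end{abstract}

\maketitle

\section{Introduction}

One of the first applications of the Jones polynomial was the proof of Tait's conjecture that a reduced alternating diagram has the fewest crossings among all diagrams of its link \cite{Kau87, Mur87, Thi87}. The argument gives no information about other links in the same concordance class, because the Jones polynomial is not a concordance invariant.

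Khovanov homology \cite{Kho00} assigns maps to concordances, so it does give some information. Lee's spectral sequence \cite{Lee05} shows that two classes in the homology of a knot survive every concordance, and their gradings give Rasmussen's invariant \cite{Ras10}. Levine and Zemke \cite{LZ19} proved that the whole homology survives a \emph{ribbon} concordance. They deduced that a ribbon concordance starting at a non-split alternating link cannot decrease the crossing number.

If a concordance class has a least element with respect to ribbon concordance, then the Khovanov homology of that element is a summand of the Khovanov homology of every member of the class. The existence of least elements is a generalization of the slice--ribbon conjecture (compare \cite{Gor81}), but one can try to establish this consequence directly. Imori, Sano, Sato, and Taniguchi \cite{ISST25} did so for the torus knots $T(2,2n+1)$, by proving that every concordance from such a knot is injective on reduced Khovanov homology. Lobb \cite{Lob26} proved that the reduced rational Khovanov homology of $T(4,5)$ is a summand of that of every concordant knot. These are the closest earlier results known to us.

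Odd Khovanov homology \cite{ORS13} agrees with the original, even, theory over $\F_2$. Migdail and Wehrli constructed its cobordism maps \cite{MW24} and studied them for ribbon 2-knots \cite{MW26}. Spyropoulos, Vidyarthi, and Zhang then showed that these maps are compatible with Daemi's spectral sequence from odd Khovanov homology to the \emph{plane Floer homology} of the branched double cover \cite{Dae15}. This gave the following.

\begin{theorem}[\cite{SVZ26}, Theorem 1.2]
\label{thm:svz}
The map on odd Khovanov homology induced by a punctured 2-knot is, up to sign, multiplication by the number of $\spinc$ structures on its branched double cover.
\end{theorem}

In Theorem \ref{thm:svz}, plane Floer homology plays the part of Lee homology. The two differ in one important way. The Lee homology of a knot has rank two, whereas the plane Floer homology of its branched double cover has rank equal to the determinant. For an alternating knot, this is the rank of the entire reduced Khovanov homology. The purpose of this paper is to carry out Rasmussen's argument with this much larger limit.

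All links are oriented and all concordances are smooth. We write $c(D)$ for the number of crossings of a diagram $D$, and $n_\pm(D)$ for the numbers of positive and negative crossings. We write $\Kh$ for Khovanov homology and $\rKh$ for the reduced theory, with coefficients in $\F_2$ unless stated otherwise.

\subsection{Statement of results}

A connected alternating diagram has two Goeritz lattices, one for each checkerboard surface. We take both to be positive definite; see Subsection \ref{ss:goeritz}.

\begin{definition}
A \emph{unit} of an integral lattice $\G$ is a vector $x\in \G\otimes\Q$ such that $x\cdot x=1$, $x\cdot\G\subset\Z$, and $nx\in\G$ for some odd integer $n$. A connected reduced alternating diagram is \emph{unit-free} if at least one of its two Goeritz lattices has no unit.
\end{definition}

For a knot, the condition says that one of the two Goeritz matrices $G$ satisfies $x^TG^{-1}x\neq1$ for all integer vectors $x$. This is a finite check. By Lemma \ref{lem:unitfree}, a connected reduced alternating diagram is unit-free in each of the following cases:
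\begin{itemize}
\item it is \emph{special}, meaning that one of its checkerboard surfaces is orientable;
\item the odd part of its determinant is square-free.
\end{itemize}

\begin{theorem}
\label{thm:main}
Let $D$ be a unit-free alternating diagram of a link $L$, and let $D'$ be any diagram of any link $L'$ concordant to $L$. Then
\[
n_+(D')\geq n_+(D)\qquad\text{and}\qquad n_-(D')\geq n_-(D).
\]
In particular, $c(D')\geq c(D)$. If $c(D')=c(D)$, then $L'$ is alternating and is a mutant of $L$.
\end{theorem}

Some hypothesis is needed, since there are nontrivial alternating slice knots. Of the 32 prime alternating knots with at most eight crossings, 27 have unit-free diagrams, and each of the other five is concordant to a knot with fewer crossings (Subsection \ref{ss:examples}). We do not know whether the hypothesis is necessary in general, and we do not determine the least crossing number in the class of an alternating link that fails it.

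Theorem \ref{thm:main} comes from a statement about cobordism maps. Call a link \emph{thin} if $\dim\rKh(L)=\det L$. Quasi-alternating links, and in particular non-split alternating links, are thin \cite{MO08}.

\begin{theorem}
\label{thm:injective}
Suppose that either
\begin{enumerate}
\item $L$ has a unit-free alternating diagram, or
\item $L$ is thin and the odd part of $\det L$ is square-free.
\end{enumerate}
Then every concordance from $L$ to any link induces a split injection on both even and odd Khovanov homology, with coefficients in $\F_2$, $\Z_{(2)}$, or $\Q$. The same holds for $\rKh$.
\end{theorem}

For the odd theory, Theorem \ref{thm:svz} shows that $\Z_{(2)}$ cannot be replaced by $\Z$, even when $L$ is the unknot.

\begin{corollary}
\label{cor:jones}
Two concordant links which both satisfy the hypothesis of Theorem \ref{thm:injective} have the same Jones polynomial. In particular, the Jones polynomial is a concordance invariant of quasi-alternating knots with square-free determinant.
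\end{corollary}

Let $\tb$ denote the maximal Thurston--Bennequin number and $\alpha$ the arc index.

\begin{corollary}
\label{cor:tb}
If $L$ has a unit-free alternating diagram and $L'$ is concordant to $L$, then $\tb(L')\leq\tb(L)$ and $\alpha(L')\geq\alpha(L)$.
\end{corollary}

For example, every knot concordant to the figure-eight knot has $\tb\leq-3$, whereas the slice--Bennequin inequality gives only $\tb\leq-1$.

We record two further consequences of the method. Proposition \ref{prop:polynomial} gives a polynomial analogue of Rasmussen's invariant that does not require thinness. Corollary \ref{cor:disks} shows that $\rKh$ cannot distinguish exotic slice disks of a thin knot, in contrast with the examples of \cite{HS24}.

\subsection{Outline of proof}

Let $C$ be a concordance from $L$ to $L'$, and let $\overline C$ be the reversed concordance from $L'$ to $L$. By general position we may assume that $C\subset\R^3\times I$, and we fix a movie for it. Write $\Sigma(-)$ for the branched double cover, and set
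\[
H(C):=\ker\big(H_1(\Sigma(L);\Z)\to H_1(\Sigma(C);\Z)\big).
\]
The proof has two steps. The first shows that, for a thin link, this group determines how much Khovanov homology survives a trip along $C$ and back. Nothing is assumed about $L'$.

\begin{proposition}
\label{prop:step1}
If $L$ is thin, then $|H(C)|$ is odd, and the endomorphism $\rKh(\overline C)\circ\rKh(C)$ of $\rKh(L)$ has rank
\[
\frac{\det L}{|H(C)|^2}.
\]
\end{proposition}

We compute the corresponding endomorphism of plane Floer homology, and find that modulo 2 it is a projection of this rank. Daemi's spectral sequence collapses for $L$, and a filtered projection has the same rank as its associated graded map. The general idea of deducing injectivity from a spectral sequence that is natural under concordance appears in \cite{Ras10, ISST25, Lob26}.

If the odd part of $\det L$ is square-free, then Proposition \ref{prop:step1} forces $H(C)=0$. The second step reaches the same conclusion for unit-free diagrams.

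\begin{proposition}
\label{prop:step2}
If $L$ has a unit-free alternating diagram, then $H(C)=0$ for every concordance $C$ starting at $L$.
\end{proposition}

Here we cap off $\Sigma(\overline C\circ C)$ with the branched covers of the two checkerboard surfaces and apply Donaldson's theorem. This use of two complementary definite fillings follows work of Greene on mutation \cite{Gre13} and of Aceto, Celoria, and Park on lens spaces \cite{ACP20}.

\begin{remark}
We take the construction of plane Floer homology and the naturality of its spectral sequence from the preprints \cite{Dae15, SVZ26}. The statements we use are Proposition \ref{prop:pfh} and Theorem \ref{thm:naturality}. We need the maps on plane Floer homology only modulo 2 and up to an overall unit, so no sign conventions enter.
\end{remark}

\subsection{Outline of paper}

Section \ref{s:pfh} computes the maps on plane Floer homology induced by concordances. In Section \ref{s:ss}, we pass to Khovanov homology and prove Proposition \ref{prop:step1}. Section \ref{s:alt} treats Goeritz lattices and proves Proposition \ref{prop:step2}. In Section \ref{s:crossings}, we deduce the main theorems and give examples.

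\section{Plane Floer homology}
\label{s:pfh}

\subsection{Rational homology cobordisms}

Plane Floer homology is defined over the ring $\Nov$ of series $\sum a_iu^{q_i}$ with $a_i\in\Z$, $q_i\in\Q$, and $q_i\to\infty$. This is an integral domain, and $\F:=\Nov/2\Nov$ is a field containing $\F_2$.

We need only the following special case of Daemi's formula for cobordism maps. In this case every Jacobian torus in the formula is a point, and every $\spinc$ structure has energy zero.

\begin{proposition}[\cite{Dae15}, Proposition 1.22; see \cite{SVZ26}, Proposition 2.2]
\label{prop:pfh}
If $Y$ is a rational homology sphere, then $\PFH(Y)$ is the free $\Nov$-module with basis $\spinc(Y)$. If $W$ is a rational homology cobordism between rational homology spheres $Y_0$ and $Y_1$, then the coefficient of $\frakt_1$ in $\PFH(W)(\frakt_0)$ is a sum of terms $\pm1$, one for each $\spinc$ structure on $W$ restricting to $\frakt_0$ and $\frakt_1$.
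\end{proposition}

The local coefficient systems used in \cite{Dae15, SVZ26} affect only the signs of these terms.

\subsection{Cobordism maps of concordances}

Let $C$ be a concordance from $L$ to $L'$, where $\det L\neq0$. Put
\[
Y=\Sigma(L),\qquad Y'=\Sigma(L'),\qquad W=\Sigma(C).
\]
Homology and cohomology have integer coefficients unless stated otherwise. Recall that $|H_1(Y)|=\det L$.

\begin{lemma}
\label{lem:homology}
The homology and cohomology groups of $(W,Y)$ and $(W,Y')$ are finite of odd order. Consequently $\det L'\neq0$ and $|H(C)|$ is odd. Moreover, the image of $H^2(W)\to H^2(Y)$ is the annihilator of $H(C)$, and so has index $|H(C)|$.
\end{lemma}

\begin{proof}
The exterior of $C$ has trivial homology relative to either end. By the transfer exact sequence, the same is true of its double cover with coefficients in $\F_2$. Gluing back the product neighborhood of the branch set gives $H_*(W,Y;\F_2)=H_*(W,Y';\F_2)=0$. This proves the first claim.

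It follows that $W$ and $Y'$ have the rational homology of $Y$. The group $H(C)$ is a quotient of $H_2(W,Y)$, so it has odd order. Finally, $H_1$ and $H_2$ of both $W$ and $Y$ are finite, so restriction on $H^2$ is identified with
\[
\operatorname{Hom}(H_1(W),\Q/\Z)\to\operatorname{Hom}(H_1(Y),\Q/\Z).
\]
The image of this map is the annihilator of $H(C)$.
\end{proof}

Let $A(C):\F[\spinc(Y)]\to\F[\spinc(Y')]$ be the reduction of $\PFH(W)$ modulo 2.

\begin{lemma}
\label{lem:matrix}
The coefficient of $\frakt'$ in $A(C)(\frakt)$ is $1$ if the pair $(\frakt,\frakt')$ extends over $W$, and is $0$ otherwise.
\end{lemma}

\begin{proof}
If the pair extends, its extensions form a torsor over the kernel of $H^2(W)\to H^2(Y)\oplus H^2(Y')$. This kernel lies in the image of $H^2(W,Y)$, so it has odd order. Now apply Proposition \ref{prop:pfh}.
\end{proof}

\begin{proposition}
\label{prop:projection}
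The endomorphism $A=A(\overline C\circ C)$ satisfies $A^3=A$ and has rank $\det L/|H(C)|^2$.
\end{proposition}

\begin{proof}
The manifold $Z=\Sigma(\overline C\circ C)$ is the double of $W$ along $Y'$. Identify both of its ends with $Y$ using this description. Let $P\subset H^2(Y)$ be the image of $H^2(W)$, and let $N\subset P$ be the image of the kernel of $H^2(W)\to H^2(Y')$. The set $T$ of $\spinc$ structures on $Y$ that extend over $W$ is an orbit of $P$.

Since $H^1(Y')=0$, a $\spinc$ structure on $Z$ is a pair of $\spinc$ structures on $W$ that agree on $Y'$. Hence $(\frakt_0,\frakt_1)$ extends over $Z$ if and only if
\[
\frakt_0,\frakt_1\in T\qquad\text{and}\qquad\frakt_0-\frakt_1\in N.
\]
In particular, the image of $H^2(Z)\to H^2(\partial Z)$ has order $|P||N|$.

On the other hand, removing a neighborhood of an arc joining the two ends of $Z$ gives a rational homology ball. By duality, the order of this image is therefore the square root of $|H^2(\partial Z)|$; see \cite[Lemma 3]{CG86}. Thus $|P||N|=\det L$. Lemma \ref{lem:homology} gives $|P|=\det L/|H(C)|$, so $|N|=|H(C)|$, which is odd.

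Apply Lemma \ref{lem:matrix} to $\overline C\circ C$. The matrix $A$ has one block of ones for each $N$-orbit in $T$, and is zero elsewhere. A square matrix of ones of odd size is idempotent of rank one over $\F$. Therefore $A^2=A$, and
\[
\rank A=\frac{|P|}{|N|}=\frac{\det L}{|H(C)|^2}.
\]

An identification of an end of $Z$ with $\Sigma(L)$ can be changed by the covering involution $\tau$. Since $\tau$ extends over $W$, it preserves $T$ and $N$, and so commutes with $A$. Thus $\tau A$ has the same rank as $A$ and satisfies $(\tau A)^3=\tau A$. The statement therefore holds for every choice of identifications.
\end{proof}

\section{From plane Floer homology to Khovanov homology}
\label{s:ss}

\subsection{The spectral sequence}

At a resolution $D_v$ of a diagram, the odd Khovanov complex is the exterior algebra $\Lambda^*V$, where $V$ is freely generated by the circles of $D_v$. Let $\epsilon:V\to\Z$ send each circle to $1$. The subalgebras $\Lambda^*(\ker\epsilon)$ form the reduced odd complex, whose homology we denote by $\rKh_{\mathrm{odd}}(L;\Z)$. With coefficients in $\F_2$, this complex computes $\rKh(L)$.

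The chain map of a movie is built from merges, splits, births, and deaths, and it preserves the reduced complex. The even and odd chain maps are specializations of a single construction \cite{MW24}, and they agree modulo 2. The map of a concordance preserves both gradings.

\begin{theorem}[\cite{Dae15}, Theorems 2--4; \cite{SVZ26}, Proposition 1.4 and \S1.2]
\label{thm:naturality}
A diagram of a link $L$ determines a complex $\PKC(L)$ of $\Nov$-modules with a finite filtration. A movie of a link cobordism $S$ determines a filtered map $\PKC(S)$. These have the following properties.
\begin{enumerate}
\item The homology of $\PKC(L)$ is $\PFH(\Sigma(L))$. The map induced on it by $\PKC(S)$ is $\PFH(\Sigma(S))$, up to a unit of $\Nov$.
\item The $E_2$ page is $\rKh_{\mathrm{odd}}(L;\Z)\otimes\Nov$, with filtration degree given by homological degree. The map induced on it by $\PKC(S)$ is the odd Khovanov map of $S$, up to a unit of $\Nov$.
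\end{enumerate}
\end{theorem}

In the cited statements, the $E_2$ page belongs to the mirror image. We have absorbed the mirror into the orientation of the branched covers, which played no role in Section \ref{s:pfh}.

\subsection{Thin links}

\begin{proposition}
\label{prop:graded}
For each diagram of a thin link $L$, the space $\F[\spinc(\Sigma(L))]$ has a finite filtration with associated graded space $\rKh(L)\otimes\F$. If $S$ is a concordance between thin links, then $A(S)$ is filtered, and $\gr A(S)$ is a nonzero scalar multiple of $\rKh(S)\otimes\F$.
\end{proposition}

\begin{proof}
Put $d=\det L$. The graded Euler characteristic of $\rKh_{\mathrm{odd}}(L;\Z)$ is the Jones polynomial. In particular the homology is nonzero over every field, so thinness gives $d\neq0$. Evaluating the polynomial at $-1$ shows that the rank of the homology is at least $d$. Since $\dim\rKh(L)=d$, the universal coefficient theorem shows that the rank is exactly $d$, that there is no 2-torsion, and that
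\[
\rKh(L)=\rKh_{\mathrm{odd}}(L;\Z)\otimes\F_2,
\]
naturally with respect to chain maps.

Let $R$ be the localization of $\Nov$ at the maximal ideal $2\Nov$. It is a domain with residue field $\F$, it is flat over $\Nov$, and odd integers are invertible in it. Tensor the spectral sequence with $R$. The $E_2$ page becomes free of rank $d$, and by Proposition \ref{prop:pfh} so does the total homology. A first nonzero differential would be a nonzero map between free modules over a domain, and so would lower the rank. Hence $E_2=E_\infty$.

Thus $\PFH(\Sigma(L))\otimes R$ has a finite filtration whose successive quotients are free and sum to $\rKh_{\mathrm{odd}}(L;\Z)\otimes R$. Such a filtration splits, so passing to the associated graded module commutes with $-\otimes_R\F$. This gives the required filtration. The statement about $S$ now follows from Theorem \ref{thm:naturality}, since units of $\Nov$ are nonzero in $\F$.
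\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step1}]
The order of $H(C)$ is odd by Lemma \ref{lem:homology}. Both ends of $\overline C\circ C$ are thin, so Proposition \ref{prop:graded} applies to it. Put $A=A(\overline C\circ C)$. By Proposition \ref{prop:projection}, it is enough to show that $\rank\gr A=\rank A$.

Since $A^3=A$, the map $A^2$ is a filtered idempotent of the same rank as $A$. The underlying filtered space is the direct sum of the image and the kernel of $A^2$, with their induced filtrations. Hence $\rank\gr(A^2)=\rank A^2$. Finally $(\gr A)^3=\gr A$, so $\gr A$ has the same rank as $(\gr A)^2=\gr(A^2)$.
\end{proof}

A slice disk becomes a concordance from the unknot when a small ball is removed from its interior.

\begin{corollary}
\label{cor:disks}
Let $C_0$ and $C_1$ be concordances from the unknot to a thin knot $K$. If the two maps $H_1(\Sigma(K))\to H_1(\Sigma(C_i))$ have the same kernel, then $\rKh(C_0)=\rKh(C_1)$. In particular, this holds for slice disks that are topologically isotopic rel boundary.
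\end{corollary}

\begin{proof}
By Lemma \ref{lem:matrix}, $A(C_i)$ sends the generator to the sum of the elements of the set $T_i$ of $\spinc$ structures on $\Sigma(K)$ that extend over $\Sigma(C_i)$. By Lemma \ref{lem:homology}, $T_0$ and $T_1$ are orbits of the same subgroup. Each has odd cardinality and is invariant under conjugation, so each contains the unique self-conjugate $\spinc$ structure. Thus $T_0=T_1$.

By Proposition \ref{prop:graded}, the two Khovanov maps differ by a nonzero scalar in $\F$. Both are defined over $\F_2$, so they are equal.
\end{proof}

\subsection{An analogue of Rasmussen's invariant}

Without thinness, the argument still applies to the $E_\infty$ page. Let $\mathbb K$ be the fraction field of $\Nov$. For a link with $\det L\neq0$, define
\[
r_L(t)=\sum_i t^i\dim_{\mathbb K}\big(E_\infty^i(L)\otimes\mathbb K\big),
\]
where $i$ is the filtration degree. Then $r_L(1)=\det L$, and the coefficients of $r_L$ are at most the corresponding ranks of $\rKh_{\mathrm{odd}}(L;\Z)$.

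\begin{proposition}
\label{prop:polynomial}
Suppose that $\det L\neq0$ and that its odd part is square-free. If $L'$ is concordant to $L$, then $r_{L'}-r_L$ has nonnegative coefficients. In particular, $r_L$ is a concordance invariant of links satisfying this hypothesis.
\end{proposition}

\begin{proof}
Let $C$ be a concordance from $L$ to $L'$. By Lemma \ref{lem:homology} and Proposition \ref{prop:projection}, $|H(C)|^2$ is an odd divisor of $\det L$. Hence $H(C)=0$, and $\PFH(\Sigma(\overline C\circ C))$ is invertible modulo 2. It is therefore invertible over $\mathbb K$.

A bijective filtered endomorphism of a finite-dimensional space maps each filtration level onto itself, and so induces an automorphism of the associated graded space. This automorphism of $E_\infty^i(L)\otimes\mathbb K$ factors through $E_\infty^i(L')\otimes\mathbb K$.
\end{proof}

\section{Alternating links}
\label{s:alt}

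\subsection{Goeritz lattices}
\label{ss:goeritz}

For any diagram $D$, let $s_A(D)$ and $s_B(D)$ be the numbers of circles in its all-$0$ and all-$1$ resolutions.

Suppose that $D$ is connected, reduced, and alternating, with $c$ crossings. The circles of the all-$0$ resolution bound the regions of one checkerboard color, which we call the $A$-regions. The remaining regions are the $B$-regions. Let $\Gamma_A$ be the graph with a vertex for each $A$-region and an edge for each crossing, and define $\Gamma_B$ in the same way. These are dual connected plane graphs without loops or bridges, and
\[
s_A(D)+s_B(D)=c+2.
\]

The \emph{Goeritz lattice} $\G_A(D)$ is generated by the vertices $v$ of $\Gamma_A$, subject to the relation $\sum v=0$. Its quadratic form is
\begin{equation}
\label{eq:form}
\Big(\sum a_vv\Big)^2=\sum_{\text{edges }vw}(a_v-a_w)^2.
\end{equation}
Equivalently, it is the lattice of integral cuts of $\Gamma_A$. It has rank $s_A(D)-1$ and determinant $\det L$. Define $\G_B(D)$ similarly. By planar duality, $\G_A(D)$ is also the lattice of integral flows on $\Gamma_B$. That is, it is the orthogonal complement of $\G_B(D)$ in the lattice $\Z^c$ with the edges as an orthonormal basis.

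Push the two checkerboard surfaces into the 4-ball and take branched double covers. This gives simply connected 4-manifolds $X_A(D)$ and $X_B(D)$, both with boundary $\Sigma(L)$. By \cite{GL78}, their intersection forms are $\varepsilon\G_A(D)$ and $-\varepsilon\G_B(D)$. The sign $\varepsilon$ depends only on orientation conventions, and not on $D$.

\begin{lemma}
\label{lem:unitfree}
If $D$ is special, or if the odd part of $\det L$ is square-free, then $D$ is unit-free.
\end{lemma}

\begin{proof}
Let $x$ be a unit of a Goeritz lattice $\G$, and let $n$ be its order in $(\G\otimes\Q)/\G$. Then $n$ is odd, so $nx\in\G$ has odd norm. The Goeritz form of an orientable surface is, up to sign, a symmetrized Seifert form, and hence is even. It therefore has no unit. This proves the first case.

The lattice $\G+\Z x$ is integral and contains $\G$ with index $n$, so $n^2$ divides $\det L$. In the second case this gives $n=1$, so $x\in\G$. By (\ref{eq:form}), a vector of norm one in $\G$ would give a bridge of the graph, which is impossible.
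\end{proof}

\subsection{Capping off a concordance}

\begin{lemma}
\label{lem:donaldson}
Let $D_0$ and $D_1$ be connected reduced alternating diagrams with $c(D_0)=c(D_1)$ and $s_A(D_0)=s_A(D_1)$. Let $Y_0$ and $Y_1$ be their branched double covers, and let $W$ be a smooth $\F_2$-homology cobordism from $Y_0$ to $Y_1$. If $\G_A(D_0)$ has no unit, then
\begin{enumerate}
\item the restriction $H^2(W)\to H^2(Y_1)$ is onto, and
\item $\G_A(D_0)$ embeds isometrically in $\G_A(D_1)$ with finite index.
\end{enumerate}
The same holds with $A$ and $B$ exchanged.
\end{lemma}

\begin{proof}
Put $c=c(D_0)$, $X_0=X_A(D_0)$, and $X_1=-X_B(D_1)$, and form the closed manifold
\[
M=X_0\cup_{Y_0}W\cup_{Y_1}X_1.
\]
It is definite, with second Betti number $(s_A(D_0)-1)+(s_B(D_1)-1)=c$. By Donaldson's theorem \cite{Don87}, its intersection lattice is $\varepsilon\Z^c$. Thus $\G_A(D_0)\oplus\G_B(D_1)$ embeds in $\Z^c$ with finite index. Let $e_1,\dots,e_c$ be an orthonormal basis of $\Z^c$.

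We claim that no $e_i$ is orthogonal to $\G_B(D_1)$. Suppose that one is. Then it lies in $\G_A(D_0)\otimes\Q$ and pairs integrally with $\G_A(D_0)$. A lift of $e_i$ to $H_2(M)$ maps to a torsion element of
\[
H_2(M,X_0)\cong H_2(W\cup X_1,Y_0)\cong H^2(W\cup X_1).
\]
The torsion of this group has odd order, because $H_1(W\cup X_1;\F_2)\cong H_1(X_1;\F_2)=0$. So an odd multiple of $e_i$ lies in $\G_A(D_0)$. This makes $e_i$ a unit, a contradiction.

Now regard the vertices $v$ of $\Gamma_B(D_1)$ as vectors in $\Z^c$. The norm of a vertex is its degree, so
\[
\sum_{i=1}^c\ \sum_v(v\cdot e_i)^2=\sum_v\deg v=2c.
\]
For each $i$, the integers $v\cdot e_i$ sum to zero, and by the claim they are not all zero. Each inner sum is therefore at least $2$, and hence exactly $2$. So each $e_i$ pairs to $+1$ with one vertex, to $-1$ with another, and to $0$ with the rest.

It follows that $(v\cdot e_i)$ is the incidence matrix of a directed graph. The number of edges joining distinct vertices $v$ and $w$ in this graph is $-v\cdot w$, so the graph is $\Gamma_B(D_1)$. Thus $\G_B(D_1)$ is embedded in $\Z^c$ in the standard way, as the lattice of cuts. Its orthogonal complement is isometric to $\G_A(D_1)$ and contains $\G_A(D_0)$. These two lattices have the same rank, which proves (2).

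The lattice of cuts is a direct summand of $\Z^c$. Indeed, if a rational combination $\sum a_vv$ lies in $\Z^c$, then $a_v-a_w$ is an integer for each edge $vw$. The graph is connected, so we may subtract a constant to make every $a_v$ an integer.

Hence $H^2(M)\to H^2(X_1)=\operatorname{Hom}(\G_B(D_1),\Z)$ is onto. The map $H^2(X_1)\to H^2(Y_1)$ is also onto, since $H^3(X_1,Y_1)\cong H_1(X_1)=0$. The composition factors through $H^2(W)$, which proves (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step2}]
Let $D$ be a unit-free diagram of $L$. Apply Lemma \ref{lem:donaldson} with $D_0=D_1=D$ to the cobordism $Z=\Sigma(\overline C\circ C)$, which is an $\F_2$-homology cobordism by Lemma \ref{lem:homology}. We find that restriction from $H^2(Z)$ to the outgoing end is onto. This restriction factors through the half of $Z$ next to that end, which is a copy of $\Sigma(C)$. Thus $H^2(\Sigma(C))\to H^2(\Sigma(L))$ is onto, and $H(C)=0$ by Lemma \ref{lem:homology}.
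\end{proof}

\section{Crossing numbers}
\label{s:crossings}

\subsection{Injectivity}

\begin{proof}[Proof of Theorem \ref{thm:injective}]
Let $C$ be a concordance starting at $L$, and put $S=\overline C\circ C$. In both cases $L$ is thin. In case (1), $H(C)=0$ by Proposition \ref{prop:step2}. In case (2), $|H(C)|^2$ is an odd divisor of $\det L$ by Proposition \ref{prop:step1}, so again $H(C)=0$. By Proposition \ref{prop:step1}, $S$ induces an automorphism of $\rKh(L)$.

To pass to unreduced homology, work over $\F_2$ and let $\nu$ be contraction with $\epsilon$. This is the operator of \cite{Shu14}. At each resolution it gives an exact sequence
\[
0\longrightarrow\Lambda^*(\ker\epsilon)\longrightarrow\Lambda^*V\xrightarrow{\ \nu\ }\Lambda^*(\ker\epsilon)\longrightarrow0.
\]
Merges and births are induced by linear maps that preserve $\epsilon$. A split is given by wedging with an element of $\ker\epsilon$, and a death is a contraction. All four therefore commute with $\nu$ modulo 2. So we obtain a short exact sequence of complexes that is natural for movies. By the five lemma, $S$ induces an automorphism of $\Kh(L)$.

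Now consider the integral chain map of $S$, in either the even or the odd theory. Its mapping cone is a finitely generated free complex that is acyclic modulo 2. The homology of the cone is therefore finite of odd order, and $S$ also induces an automorphism over $\Z_{(2)}$ and over $\Q$.

In every case, the map of $\overline C$ followed by the inverse of this automorphism is a left inverse for the map of $C$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:jones}]
Theorem \ref{thm:injective} gives injections on $\rKh$ in both directions, and they preserve the bigrading. The two homologies are thus isomorphic as bigraded spaces, and so have the same graded Euler characteristic.
\end{proof}

\subsection{The extreme classes}

Let $D$ be a connected reduced alternating diagram of $L$, and write $n_\pm$, $s_A$, and $s_B$ for its data. Since $\Gamma_A$ has no loops, every edge of the cube leaving the all-$0$ resolution is a merge. The product of all circles in that resolution is therefore a cycle. It is not a boundary, since it lies in the lowest homological degree.

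Similarly, every edge entering the all-$1$ resolution is a split. So the element $1$ of that resolution is a cycle which is not a boundary. Writing the homological degree first, we obtain
\begin{equation}
\label{eq:extreme}
\Kh^{-n_-,\ n_+-2n_--s_A}(L)\neq0\qquad\text{and}\qquad\Kh^{n_+,\ 2n_+-n_-+s_B}(L)\neq0.
\end{equation}
If $D$ is unit-free, then by Theorem \ref{thm:injective} every link concordant to $L$ has nonzero homology in these same two bidegrees.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The complex of $D'$ is supported in homological degrees from $-n_-(D')$ to $n_+(D')$. Comparing with (\ref{eq:extreme}) gives $n_\pm(D')\geq n_\pm(D)$.

Suppose now that $c(D')=c(D)=c$, so that $n_\pm(D')=n_\pm$. In homological degree $-n_-$, the lowest quantum degree in the complex of $D'$ is $n_+-2n_--s_A(D')$. Hence $s_A(D')\geq s_A(D)$. In the same way $s_B(D')\geq s_B(D)$, and so
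\[
s_A(D')+s_B(D')\geq c+2.
\]

The diagram $D'$ is connected, because $\det L'\neq0$. A connected diagram satisfies $s_A+s_B\leq c+2$, with equality only if it is a connected sum of alternating diagrams \cite{Tur87}. Turning over some of the summands, we obtain a connected alternating diagram $D''$ of $L'$ with $c$ crossings. It is reduced, since by the first paragraph no diagram of $L'$ has fewer crossings. The inequalities above also apply to $D''$, and they give $s_A(D'')=s_A(D)$ and $s_B(D'')=s_B(D)$.

Assume that $\G_A(D)$ has no unit; the other case is symmetric. Apply Lemma \ref{lem:donaldson} to the branched double cover of a concordance from $L$ to $L'$. It embeds $\G_A(D)$ in $\G_A(D'')$ with some finite index $k$, so $\det L=k^2\det L'$. Both links are thin, so Theorem \ref{thm:injective} gives $\det L\leq\det L'$. Hence $k=1$, and the two lattices are isometric.

The Goeritz lattice of an alternating diagram determines the Heegaard Floer homology of the branched double cover, with its absolute and relative $\spinc$ gradings \cite[\S3]{OS05}. By \cite[Theorem 1.1]{Gre13}, this graded group determines a connected reduced alternating diagram up to mutation. Thus $L$ and $L'$ are mutants.
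\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:tb}]
Let $\kappa(L)$ be the least value of $j-i$ for which the integral even Khovanov homology of $L$ is nonzero in bidegree $(i,j)$. Ng proved that $\tb\leq\kappa$, with equality for non-split alternating links \cite{Ng05}. The even Khovanov homology of such a link has no odd torsion \cite{Shu14}. Theorem \ref{thm:injective}, with coefficients in $\Z_{(2)}$, therefore gives
\[
\tb(L')\leq\kappa(L')\leq\kappa(L)=\tb(L).
\]

Let $D$ be the unit-free diagram of $L$, and let $w$ be its writhe. The first class in (\ref{eq:extreme}) is the reduction of an integral cycle, so $\kappa(L)\leq w-s_A$. The mirror diagram is also unit-free, so the mirror $mL'$ satisfies $\tb(mL')\leq-w-s_B$. Matsuda's inequality \cite{Mat06} now gives
\[
\alpha(L')\geq-\tb(L')-\tb(mL')\geq s_A+s_B=c(D)+2.
\]
Finally, $c(D)+2\geq\alpha(L)$ by \cite{BP00}.
\end{proof}

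\subsection{Examples}
\label{ss:examples}

The twist knot with $n+2$ crossings has genus one and determinant $2n+1$. One of its Goeritz matrices is
\[
G=\begin{pmatrix}2&-1\\-1&n+1\end{pmatrix}.
\]
The equation $x^TG^{-1}x=1$ reads $(2n+1)x_1^2+(x_1+2x_2)^2=2(2n+1)$. It has no integer solution unless $2n+1$ is a square. For all other $n$, every concordant knot has at least $n+2$ crossings.

Among the 32 prime alternating knots with at most eight crossings, only
\[
6_1,\quad 8_8,\quad 8_9,\quad 8_{10},\quad 8_{11},\quad 8_{18}
\]
have a determinant that is not square-free. The first three are slice, and the next two are concordant to trefoils \cite{Liv04}. So the conclusion of Theorem \ref{thm:main} fails for these five.

The graphs of $8_{18}$ are wheels with four spokes. Using the four rim vertices as a basis, we find
\[
x^TG^{-1}x=\frac{(p+q)^2}{4}+\frac{(p-q)^2}{20}+\frac{(x_1-x_3)^2+(x_2-x_4)^2}{6},
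\]
where $p=x_1+x_3$ and $q=x_2+x_4$. Suppose that this equals $1$. The last numerator is then divisible by $3$, so both $x_1-x_3$ and $x_2-x_4$ are divisible by $3$. They must vanish, since otherwise the last term exceeds $1$. Hence $p$ and $q$ are even. Similarly $5$ divides $p-q$, which forces $p=q$. The value is then $p^2$, which is even, a contradiction.

Thus $8_{18}$ has a unit-free diagram. Among prime alternating knots with at most eight crossings, Theorem \ref{thm:main} therefore applies to exactly those that minimize crossing number in their concordance class.

\end{document}
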